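\documentclass[12pt]{amsart}
\usepackage{amscd,amssymb}

\newcommand{\sA}{\mathcal{A}}
\newcommand{\sM}{\mathcal{M}}
\newcommand{\sN}{\mathcal{N}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sP}{\mathcal{P}}
\newcommand{\sV}{\mathcal{V}}
\newcommand{\sW}{\mathcal{W}}
\newcommand{\sX}{\mathcal{X}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\F}{\mathbf{F}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\bL}{\mathbb{L}}
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Bl}{\operatorname{Bl}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\DA}{\mathbf{DA}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\spe}{\operatorname{sp}}
\newcommand{\rat}{{\operatorname{rat}}}
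\newcommand{\homo}{{\operatorname{hom}}}
\newcommand{\num}{{\operatorname{num}}}
\newcommand{\HR}{\textup{(H$_R$)}}
\newcommand{\NR}{\textup{(N$_R$)}}

\swapnumbers
\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem{prop}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{rk}[lemma]{Remark}
\newtheorem{defn}[lemma]{Definition}

\numberwithin{equation}{section}

\begin{document}

\title[Extension of cycles and the standard conjectures]{On the extension of algebraic cycles and the standard conjectures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The height pairing of Beilinson and Bloch rests on the conjecture that a homologically trivial cycle on the generic fibre of a semi-stable scheme extends to a cycle which is numerically trivial on the special fibre. This is known to follow from Grothendieck's standard conjectures. We prove a converse: the extension conjecture implies the standard conjecture of Lefschetz type over finite fields. Its variant for numerically trivial cycles, which mentions no cohomology theory, implies the conjecture of Lefschetz type over every field, hence all the standard conjectures in characteristic $0$. The proof shows that the parity of a motive is inherited by its nearby motive, and that a complex of motives of pure parity splits.
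\end{abstract}
\maketitle

\tableofcontents

\section*{Introduction}

This article deduces the standard conjecture of Lefschetz type from a continuity property of numerical equivalence. We follow the method of \cite{AK} and \cite{mult}, which is to separate a formal argument in a rigid tensor category from the geometry that feeds it.

Let $R$ be an excellent henselian discrete valuation ring with fraction field $K$ and algebraically closed residue field $k$. Let $\sV$ be a strictly semi-stable projective $R$-scheme. Call a cycle class on the generic fibre $\sV_K$ \emph{extendable} if it is the restriction of a cycle class on $\sV$ whose restriction to each component of the special fibre is numerically trivial. We consider two conditions on $R$:
\begin{itemize}
\item[\HR] for all $\sV$, homologically trivial classes on $\sV_K$ are extendable;
\item[\NR] for all $\sV$, numerically trivial classes on $\sV_K$ are extendable.
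\end{itemize}
Clearly \NR\ implies \HR. The first condition is the local hypothesis under which Beilinson \cite[\S 2.2]{beil} and Bloch \cite[Assumption 2]{bloch} define their height pairings. The second was conjectured by Kahn for function fields \cite{refined}.

Both are known to be \emph{consequences} of the standard conjectures. This goes back to Bloch--Gillet--Soul\'e \cite{BGS} and K\"unnemann \cite{kunn}; a general statement is Zhang's \cite[Th. 1.6.4]{zhang}. We prove implications in the other direction. Write $B(X)$ for the conjecture of Lefschetz type for $X$.

\begin{itemize}
\item If \NR\ holds for $R=\bar\F_p[[t]]$, then $B(X)$ holds for every smooth projective $X$ over every field of characteristic $p$. If it holds for the Witt ring $R=W(\bar\F_p)$ for infinitely many $p$, then all the standard conjectures hold in characteristic $0$, and so does the Hodge conjecture for abelian varieties (Theorem \ref{tmain}).
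\item If $k=\bar\F_p$, then \HR\ already implies $B(X)$ for the special fibre $X$ of every smooth projective $R$-scheme. When $R$ has characteristic $p$, this covers all smooth projective varieties over finite fields (Theorem \ref{tfin}).
\item Over $\C$, the standard conjectures are \emph{equivalent} to the conjunction of the sign conjecture and of \HR\ for the henselisation $R$ of $\C[t]_{(t)}$ (Theorem \ref{tC}).
\item If $R$ is a $k$-algebra, then \HR\ implies that numerical motives over $k$ form a Tannakian category after the usual change of signs, the signs being those of the multiplicities of \cite{mult} (Theorem \ref{tnum}).
\end{itemize}

In particular, the conjecture of \cite{refined} implies the conjecture of Lefschetz type in characteristic $p$ (Corollary \ref{ckahn}). These are implications between open conjectures: we do not prove the standard conjectures, and we say nothing on the conjecture of Hodge type in characteristic $p$. They show that the hypothesis used to define heights cannot be proved in general without settling the conjecture of Lefschetz type over finite fields.

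Here is the idea. Let $Y$ be a smooth hypersurface section of $X$. We degenerate a double cover of $X$ into two copies of $X$ glued along $Y$. The anti-invariant part $T$ of the motive of the cover has cohomology only in the middle degree, so an exterior or symmetric power of $T$ is homologically trivial. We apply \HR\ to the projector which defines this power. It follows that the nearby motive of $T$ has pure parity modulo numerical equivalence. Its weight complex must then split, and the splitting is an algebraic left inverse of the restriction from $X$ to $Y$. Hodge theory over $\C$, and Deligne's gcd theorem over a finite field, turn this into $B(X)$.

The conjecture of Lefschetz type was known to follow from the equality of homological and numerical equivalence (see \cite{kleiman2}, \cite{smirnov}) and, in characteristic $0$, from the existence of a motivic $t$-structure \cite{beil2}. Carrying the vanishing of a Schur functor along motivic nearby cycles is an idea of Ayoub \cite{ayoub1}, who works modulo rational equivalence. Our use of the gcd theorem is inspired by Katz--Messing \cite{KM}, and the Hodge-theoretic step is a standard argument of Lieberman and Kleiman (compare \cite{arapura}). Proposition \ref{psplit} is in the line of \cite[Prop. 4.10]{mult}, where the sign conjecture is used to control numerically trivial morphisms.

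\subsection*{Terminology and notation}
Chow groups and motives have rational coefficients. For a field $F$ we write $\sM_\rat(F)$, $\sM_\homo(F)$, $\sM_\num(F)$ for the categories of contravariant pure motives, $h(X)$ for the motive of $X$ and $\bL$ for the Lefschetz motive. The category $\sM_\num(F)$ is abelian semi-simple \cite{jannsen}. We use geometric $\ell$-adic cohomology $H^*$, with $\ell$ invertible in $R$, and omit Tate twists. A map between cohomology groups is \emph{algebraic} if it is induced by an algebraic correspondence. The \emph{sign conjecture} for $X$ says that the projector onto the even part of $H^*(X)$ is algebraic. Over a finite field or $\bar\F_p$, all K\"unneth projectors are algebraic \cite{KM}.

We use $B(X)$ in Kleiman's form (\cite[Th. 2.9]{kleiman}, \cite[Th. 4-1]{kleiman2}): for $X$ of pure dimension $d$, it holds if and only if
\begin{equation}\label{eqB}
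\text{for each $j<d$ there is an algebraic isomorphism $H^{2d-j}(X)\to H^j(X)$.}
\end{equation}
It then follows that the inverses of the hard Lefschetz isomorphisms, the K\"unneth projectors and the Hodge involution $*$ are algebraic.

Unless stated otherwise, $R,K,k$ are as above and $\varpi$ is a uniformiser. We write $k\langle t\rangle$ for the henselisation of $k[t]_{(t)}$. An $R$-scheme is \emph{semi-stable} if it is regular, flat and projective, and its special fibre is a reduced divisor with simple normal crossings. Its generic fibre is then smooth.

\section{Complexes of pure parity in rigid tensor categories}

Let $\sA$ be a pseudo-abelian rigid $\Q$-linear tensor category with $\End(\1)=\Q$. We write $\tr$ for the categorical trace and $\chi(M)=\tr(1_M)$.

\begin{defn}
An object has \emph{parity $+1$} if it is killed by some exterior power, and \emph{parity $-1$} if it is killed by some symmetric power.
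\end{defn}

These are the positive and negative objects of \cite{kimura}, \cite[\S 9]{AK}. Parity passes to direct summands and is preserved by tensor functors. If $M$ has parity $\epsilon$, then
\begin{equation}\label{eqchi}
\epsilon\chi(M)\ge 0,
\end{equation}
because $\chi(\Lambda^nM)=\binom{\chi(M)}{n}$ and $\chi(S^nM)=\binom{\chi(M)+n-1}{n}$.

If $\sA$ is semi-simple, the homotopy category $K^b(\sA)$ is the category of graded objects of $\sA$ with the Koszul sign rule. So if $\bigoplus M^n[-n]$ has parity $\epsilon$, then $M^n$ has parity $(-1)^n\epsilon$.

For the rest of this section, we assume given a faithful tensor functor $H=H^+\oplus H^-$ from $\sA$ to finite-dimensional super vector spaces over a field of characteristic $0$. We also assume that the projectors $\pi^\pm$ onto $H^\pm(M)$ come from $\End(M)$, for every $M$. Let $\sN$ be the ideal of numerically trivial morphisms and $\bar\sA=\sA/\sN$.

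If $f\in\sN(M,M)$, then $\Tr(f^n\mid H^\pm(M))=\pm\tr(f^n\pi^\pm)=0$ for all $n>0$, so $f$ is nilpotent. Hence idempotents and isomorphisms lift from $\bar\sA$ to $\sA$. The category $\bar\sA$ is semi-simple \cite[Lemma 4.2]{mult}. Our example is $\sA=\sM_\homo(k)$ under the sign conjecture.

\begin{prop}\label{psplit}
Let $C\in K^b(\sA)$. If its image $\bar C\in K^b(\bar\sA)$ has parity $+1$ or $-1$, then $C$ is homotopy equivalent to a complex with zero differential.
\end{prop}

\begin{proof}
We first reduce to the case where the differential $\partial$ lies in $\sN$. Suppose that $\bar\partial^n\ne0$. By semi-simplicity there are a simple object $\bar S$ and morphisms $\bar a:\bar S\to\bar C^n$, $\bar b:\bar C^{n+1}\to\bar S$ with $\bar b\bar\partial^n\bar a=1$. Lift them to $S,a,b$. Then $b\partial^na$ is invertible, so $C$ is the direct sum of the contractible complex $S\xrightarrow{1}S$ and of another complex. Removing the first summand lowers the length of $\bigoplus\bar C^n$, so the process stops.

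Now $\bar C=\bigoplus\bar C^n[-n]$. If $\bar C$ has parity $\epsilon$, then $\bar C^n$ has parity $\epsilon_n=(-1)^n\epsilon$. Let $D$ be the image of $\pi^{-\epsilon_n}$ on $C^n$. Then $\epsilon_n\chi(D)=-\dim H(D)$. But $\bar D$ has parity $\epsilon_n$, so $H(D)=0$ by \eqref{eqchi}. Thus $H(C^n)$ and $H(C^{n+1})$ are concentrated in opposite parities. Hence $H(\partial^n)=0$, and $\partial^n=0$.
\end{proof}

\begin{lemma}\label{lquasi}
If a complex $(C,\partial)$ in an additive category is homotopy equivalent to a complex with zero differential, there is a map $\sigma$ of degree $-1$ with $\partial\sigma\partial=\partial$.
\end{lemma}

\begin{proof}
Let $f,g$ be the homotopy equivalences, with $1_C-gf=\partial\sigma+\sigma\partial$. Since $\partial g=0$, composing on the left with $\partial$ gives the claim.
\end{proof}

\section{Nearby motives modulo numerical equivalence}

\subsection{The tools}
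Let $\DA(S)$ be the category of \'etale motives with rational coefficients over a scheme $S$, and $\DA_c(S)$ its subcategory of constructible objects \cite{ayoub2}. It agrees with the category of Beilinson motives of \cite{CD}. For $f:V\to\Spec F$ projective, possibly singular, put $h(V)=f_*\1$, and put $\bL=\1(-1)[-2]$. This makes $\sM_\rat(F)$ a tensor subcategory of $\DA_c(F)$. We use the following results.

\smallskip
(1) For $S$ regular of finite type over $R$, $K$ or $k$, one has
\[\Hom_{\DA(S)}(\1,\bL^{-m})=CH^m(S),\]
compatibly with pull-backs \cite[Cor. 14.2.14]{CD}. For $S$ smooth and connected over $k$, the group $\Hom(\1,\1[n])$ is $\Q$ if $n=0$ and is $0$ otherwise.

\smallskip
(2) There is an exact symmetric monoidal functor, the \emph{weight complex}
\[\wt:\DA_c(k)\to K^b(\sM_\rat(k)),\]
which is the identity on $\sM_\rat(k)$ (\cite{bond1}, \cite{bond2}, \cite{aoki}). We write $\wt_\homo$ and $\wt_\num$ for its reductions modulo homological and numerical equivalence.

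\smallskip
(3) For $f:\sV\to\Spec R$ quasi-projective, let $j$ and $\iota$ be the inclusions of the generic and special fibres. There is an exact functor $\Psi_f:\DA(\sV_K)\to\DA(\sV_k)$, the \emph{total nearby motive}, with a natural transformation $\spe:\iota^*\to\Psi_fj^*$. Both commute with smooth pull-backs and projective push-forwards. The map $\spe:\1\to\Psi_f\1$ is invertible if $f$ is smooth. For $f$ the identity, we get a symmetric monoidal functor
\[\Psi:\DA_c(K)\to\DA_c(k).\]
See \cite[\S 10]{ayoub2}, in particular Th.~10.19 there, and \cite[Ch. 1]{preis}.

\smallskip
(4) If $\sV$ and $\sV'$ are semi-stable, then $\sV\times_R\sV'$ becomes semi-stable after blow-ups with centres in the special fibre (\cite[Prop. 2.1]{hartl}, \cite[Lemma 1.9]{saito}).

\smallskip
By (2) and (3), we have a symmetric monoidal functor
\[\Phi=\wt_\num\circ\Psi:\sM_\rat(K)\to K^b(\sM_\num(k)).\]

\subsection{Extendable cycles}

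\begin{prop}\label{pkill}
Let $\sV$ be semi-stable and let $z\in CH^m(\sV_K)$ be extendable. View $z$ as a morphism $\1\to h(\sV_K)\otimes\bL^{-m}$. Then $\Phi(z)=0$.
\end{prop}

\begin{proof}
Let $V_1,\dots,V_n$ be the components of $\sV_k$. Choose an extension $\tilde z\in CH^m(\sV)$ which is numerically trivial on each $V_i$. By (1), it is a morphism $\1\to f_*\1\otimes\bL^{-m}$ in $\DA(R)$. By proper base change and the naturality of $\spe$, we have a commutative square
\[\begin{CD}
\1@>{\iota^*\tilde z}>> h(\sV_k)\otimes\bL^{-m}\\
@V{\spe}V{\wr}V @VV{\spe}V\\
\Psi\1@>{\Psi(z)}>>\Psi(h(\sV_K)\otimes\bL^{-m}).
\end{CD}\]
So it suffices to show that $\wt_\num(\iota^*\tilde z)=0$.

Let $G$ be the fibre of the restriction $h(\sV_k)\to\bigoplus h(V_i)$. By the Mayer--Vietoris triangles for closed covers, $G$ is a successive extension of the objects $h(V_I)[1-|I|]$ with $|I|\ge2$, where $V_I=\bigcap_{i\in I}V_i$ is smooth and projective. Hence $\wt_\num(G\otimes\bL^{-m})$ is concentrated in degrees $\ge1$, and receives no nonzero morphism from $\1$. Therefore
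\[\Hom\big(\1,\wt_\num(h(\sV_k)\otimes\bL^{-m})\big)\to\bigoplus_i CH^m(V_i)/\num\]
is injective. It sends $\wt_\num(\iota^*\tilde z)$ to $(\tilde z|_{V_i})_i=0$.
\end{proof}

\begin{cor}\label{cparity}
Assume \HR. Let $V$ be the generic fibre of a semi-stable scheme of pure relative dimension $d$. Let $M$ be a direct summand of $h(V)$ in $\sM_\rat(K)$ such that $H^j(M)=0$ for $j\ne d$. Then $\Phi(M)$ has parity $(-1)^d$.
\end{cor}

\begin{proof}
Let $n=\dim H^d(M)+1$. Put $P=\Lambda^nM$ if $d$ is even and $P=S^nM$ if $d$ is odd. Then $H^*(P)=0$. So $P$ is the image of a homologically trivial idempotent
\[e\in\End(h(V^n))=CH^{nd}(V^{2n}).\]
By (4), $V^{2n}$ has a semi-stable model, and $e$ is extendable by \HR. By Proposition \ref{pkill}, $\Phi$ kills the morphism
\[\1\to h(V^n)^\vee\otimes h(V^n)\simeq h(V^{2n})\otimes\bL^{-nd}\]
adjoint to $e$. As $\Phi$ is monoidal, it kills $e$. Hence $\Phi(P)=0$. As $\Phi$ is symmetric, $\Phi(P)$ is $\Lambda^n\Phi(M)$ or $S^n\Phi(M)$ respectively.
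\end{proof}

\subsection{Special fibres with two components}
The next statement is a special case of computations of Ayoub. We include a proof from the properties listed above.

\begin{prop}\label{ptwo}
Let $\sW$ be semi-stable, with $\sW_k=X_1\cup X_2$ for smooth divisors $X_1,X_2$ without common component, and let $Y=X_1\cap X_2$. Then $\wt(\Psi h(\sW_K))$ is represented by a complex
\[h(Y)\otimes\bL\longrightarrow h(X_1)\oplus h(X_2)\overset{\rho}{\longrightarrow}h(Y)\]
in degrees $-1,0,1$, where $\rho$ is the difference of the restrictions.
\end{prop}

\begin{proof}
Let $f$ be the structural morphism and $E$ the cone of $\spe:\1\to\Psi_f\1$. By (3), $E$ is supported on $Y$. We claim that $E|_Y\simeq\bL[1]$.

Consider first the blow-up $q:\sP\to\P^1_R$ of a closed point $x$ of the special fibre. It is an isomorphism on generic fibres, so $(q_k)_*\Psi_{\sP}\1=\Psi_{\P^1}\1=\1$. On the other hand $(q_k)_*\1=\1\oplus x_*\bL$, and $(q_k)_*\spe$ is the identity on the first summand. Its cone is therefore $x_*\bL[1]$. This proves the claim for $\sP$.

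In general, near a point of $Y$ choose equations $u,v$ of $X_1,X_2$ with $uv=\varpi$. They define a smooth morphism to the chart $\Spec R[u,v]/(uv-\varpi)$ of $\sP$. So $E'=E|_Y\otimes\bL^{-1}[-1]$ is Zariski-locally isomorphic to $\1$. On a connected component of $Y$, (1) and induction on the size of a trivialising open cover show that $\Hom(\1,E'[n])$ is $\Q$ for $n=0$ and is $0$ otherwise, restriction to any nonempty open subset being bijective. A generator of $\Hom(\1,E')$ is then an isomorphism. The claim follows.

Pushing forward to $\Spec k$, we get an exact triangle
\[h(Y)\otimes\bL\to h(\sW_k)\to\Psi h(\sW_K)\to h(Y)\otimes\bL[1].\]
By Mayer--Vietoris, $\wt(h(\sW_k))$ is the complex $\rho$ placed in degrees $0,1$. The proposition follows by taking the cone.
\end{proof}

\section{A degenerating double cover}\label{scover}

Let $\sX\subset\P^N_R$ be smooth and projective, of pure relative dimension $d\ge1$, with special fibre $X$. By a \emph{smooth section} of $X$ we mean a transversal intersection $Y=X\cap\{s=0\}$, where $s$ is a form of some degree $a\ge 1$. By Bertini's theorem, choose a form $g$ of degree $2a$ which cuts out a smooth section $Z$ of $Y$ (empty if $d=1$). Write
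\[Z\overset{b}{\longrightarrow}Y\overset{i}{\longrightarrow}X\]
for the inclusions. Lift $s$ and $g$ to forms over $R$. Note that $Y$ is again the special fibre of a smooth projective $R$-scheme, namely $\sX\cap\{s=0\}$.

In the total space of $\sO_\sX(a)$, with fibre coordinate $u$, let $\sW'$ be the hypersurface
\[u(u-s)=\varpi g.\]
It is finite and flat of degree $2$ over $\sX$. Let $\sW$ be the blow-up of $\sW'$ along the ideal $(u,\varpi)$, and let $W=\sW_K=\sW'_K$.

\begin{lemma}\label{lmodel}
The scheme $\sW$ is semi-stable. Its special fibre is the union of $X_1=\Bl_ZX$ and $X_2=X$, glued along the strict transform of $Y$ in $X_1$ and along $Y\subset X_2$.
\end{lemma}

\begin{proof}
Put $v=u-s$. The special fibre of $\sW'$ consists of the two copies $\{u=0\}$ and $\{v=0\}$ of $X$, which meet along $Y$. Away from $Y$, $\sW'$ is smooth over $R$. Along $Y$, the functions $u,v$ are part of a system of \'etale coordinates on the total space. Along $Y-Z$, the function $g$ is a unit, so $uv=\varpi g$ is semi-stable. At all these points the ideal $(u,\varpi)$ is principal.

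Along $Z$, the functions $u,v,g$ are part of a system of \'etale coordinates. In the chart $u=\varpi u'$ of the blow-up, the equation becomes $g=u'v$, which is smooth over $R$. In the chart $\varpi=u\varpi'$, it becomes $v=\varpi'g$. This chart has coordinates $u,\varpi',g,\dots$ with the single relation $u\varpi'=\varpi$, so it is semi-stable.

The special fibre of the first chart and the divisor $\{u=0\}$ of the second are the two charts of the blow-up of $X$ along $(v,g)$, that is, along $Z$. The divisor $\{\varpi'=0\}$ maps isomorphically to $\{v=0\}$. The two meet along $\{u=\varpi'=0\}$, which is the strict transform of $Y$.
\end{proof}

Let $\varphi:W\to\sX_K$ be the double cover. The idempotent $\frac12\varphi^*\varphi_*$ gives a decomposition
\[h(W)=h(\sX_K)\oplus T\]
in $\sM_\rat(K)$.

\begin{lemma}\label{lmiddle}
We have $H^j(T)=0$ for $j\ne d$.
\end{lemma}

\begin{proof}
Let $U\subset\sX_{\bar K}$ be the affine open subset where the discriminant $s^2+4\varpi g$ does not vanish. In every characteristic, $\varphi$ is \'etale over $U$, and its geometric fibres outside $U$ have one point. So $\varphi_*\Q_\ell/\Q_\ell$ is the extension by zero of a lisse sheaf on $U$. By Artin's vanishing theorem and Poincar\'e duality on $U$, its cohomology vanishes in degrees $<d$. Thus $W$ and $\sX_K$ have the same Betti numbers in degrees $<d$. By Poincar\'e duality they also do in degrees $>d$.
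\end{proof}

\begin{thm}\label{tcover}
Assume \HR. In $K^b(\sM_\rat(k))$ there is an isomorphism
\begin{multline}\label{eqC}
\Big[h(Y)\otimes\bL\to h(X)\oplus h(X)\oplus (h(Z)\otimes\bL)\xrightarrow{(i^*,\,-i^*,\,b_*)}h(Y)\Big]\\
\simeq h(X)\oplus C_T,
\end{multline}
where the left hand side sits in degrees $-1,0,1$, the summand $h(X)$ on the right sits in degree $0$, and the image of $C_T$ in $K^b(\sM_\num(k))$ has parity $(-1)^d$.
\end{thm}

\begin{proof}
We compute $\wt(\Psi h(W))$ in two ways. We have $h(X_1)=h(X)\oplus (h(Z)\otimes\bL)$. The exceptional divisor of $X_1$ meets the strict transform of $Y$ transversally along $Z$, so the restriction $h(X_1)\to h(Y)$ is $(i^*,b_*)$. By Proposition \ref{ptwo} and Lemma \ref{lmodel}, we get the left hand side.

Since $\sX$ is smooth, $\Psi h(\sX_K)=h(X)$. This gives the right hand side, with $C_T=\wt(\Psi T)$. The parity statement follows from Corollary \ref{cparity} and Lemma \ref{lmiddle}.
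\end{proof}

\section{Application: the signs of the multiplicities}

Recall from \cite[Prop. 2.2 and Th. 4.6]{mult} that a simple numerical motive $S$ has a multiplicity $\mu(S)$. It is a nonzero integer, and $\chi(S)$ is a positive multiple of it. It is not known in general whether $S$ has a parity.

\begin{thm}\label{tnum}
Suppose that $R$ is a $k$-algebra and that \HR\ holds. Then every simple object $S$ of $\sM_\num(k)$ has parity equal to the sign of $\mu(S)$. Consequently $\sM_\num(k)$ becomes Tannakian when its commutativity constraint is twisted by the parity grading.
\end{thm}

\begin{proof}
We show by induction on $d$ that, for $X$ smooth projective of pure dimension $d$, every simple summand of $h(X)\in\sM_\num(k)$ has a parity. This is clear for $d=0$. For $d>0$, apply Theorem \ref{tcover} to $\sX=X\times_kR$ and reduce modulo numerical equivalence.

The cohomology of \eqref{eqC} in degree $0$ is $h(X)\oplus M$, where $M$ has parity $(-1)^d$. By semi-simplicity, the middle term of the left hand side is the sum of this cohomology, of a summand of $h(Y)\otimes\bL$ and of a summand of $h(Y)$. Cancelling one copy of $h(X)$, we find that $h(X)$ is a summand of
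\[M\oplus (h(Y)\otimes\bL)\oplus h(Y).\]
This completes the induction.

By \eqref{eqchi}, the parity of $S$ is the sign of $\chi(S)$, hence of $\mu(S)$. Parities multiply under tensor products \cite[Prop. 5.10]{kimura}. After twisting the commutativity constraint, all Euler characteristics are therefore integers $\ge0$, and Deligne's criterion \cite[Th. 7.1]{tann} applies.
\end{proof}

\section{The conjecture of Lefschetz type for the special fibre}

\subsection{Inverting the restriction to a section}

\begin{prop}\label{pweak}
Assume \HR\ and the sign conjecture over $k$. Let $X$ be the special fibre of a smooth projective scheme $\sX\subset\P^N_R$ of pure relative dimension $d\ge1$, and let $i:Y\to X$ be a smooth section. For every $j\le d-1$, the map $i^*:H^j(X)\to H^j(Y)$ has an algebraic left inverse $r_j$.
\end{prop}

\begin{proof}
We use the notation of Section \ref{scover}. By Proposition \ref{psplit}, the image of $C_T$ in $K^b(\sM_\homo(k))$ is homotopy equivalent to a complex with zero differential. So the same is true of the left hand side of \eqref{eqC}. By Lemma \ref{lquasi}, there are algebraic maps $\sigma_1:H^j(Y)\to H^j(X)$ and $\sigma_2:H^j(Y)\to H^{j-2}(Z)$ such that
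\begin{equation}\label{eqsigma}
y=i^*\sigma_1y+b_*\sigma_2y\qquad\text{for all }y\in i^*H^j(X).
\end{equation}

We now argue by induction on $j$, for all pairs $(\sX,Y)$ at once. We have $j-2<\dim Z$, so $b^*i^*:H^{j-2}(X)\to H^{j-2}(Z)$ is bijective by the weak Lefschetz theorem. Its inverse $\tau$ is algebraic: if $j<2$ it is $0$, and otherwise we apply the induction hypothesis to $Y\subset X$ and to $Z\subset Y$.

Let $L$ be the hyperplane class. For $x\in H^{j-2}(Z)$ we have
\[b_*x=b_*b^*i^*\tau x=i^*(2aL\cdot\tau x).\]
Put $r_j=\sigma_1+2aL\,\tau\sigma_2$. Then \eqref{eqsigma} reads $i^*r_ji^*=i^*$ on $H^j(X)$. Since $i^*$ is injective in this degree, $r_ji^*=1$.
\end{proof}

The transpose of $r_j$ is an algebraic injection
\[{}^tr_j:H^{2d-j}(X)\to H^{2(d-1)-j}(Y).\]

\subsection{The complex case}

\begin{thm}\label{tC}
Let $R=\C\langle t\rangle$. The following conditions are equivalent:
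\begin{itemize}
\item[(i)] The standard conjectures hold over $\C$.
\item[(ii)] The sign conjecture holds over $\C$, and \NR\ holds.
\item[(iii)] The sign conjecture holds over $\C$, and \HR\ holds.
\end{itemize}
\end{thm}

\begin{proof}
We may use Betti cohomology. Recall that in characteristic $0$ all the standard conjectures follow from $B$, and that they then imply $\sM_\homo=\sM_\num$ \cite{kleiman2}. The implication (ii) $\Rightarrow$ (iii) is clear.

(iii) $\Rightarrow$ (i). We prove $B(X)$ by induction on $d=\dim X$. Apply Proposition \ref{pweak} to $X\times_\C R$ and to a smooth section $Y$, and let $j<d$. By $B(Y)$, the Hodge involution
\[*:H^{2(d-1)-j}(Y)\to H^j(Y)\]
is algebraic. By the Hodge--Riemann relations, the form $\langle x,*y\rangle$ polarises $H^{2(d-1)-j}(Y)$ up to sign. It is therefore nondegenerate on the Hodge substructure ${}^tr_jH^{2d-j}(X)$. This means that $r_j\circ*\circ{}^tr_j$ is an isomorphism, and \eqref{eqB} holds.

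(i) $\Rightarrow$ (ii). This is the known direction; we recall the argument. It suffices to prove \HR. A semi-stable scheme $\sV$ of relative dimension $d$, with a cycle on it, comes from a family over a complex curve. Let $V_i$ be the components of the special fibre $V_0$. Let $z\in CH^m(\sV_K)$ be homologically trivial, and let $\tilde z$ be any extension of it.

By the Clemens--Schmid sequence \cite{clemens}, the class of $\tilde z$ in $H^{2m}(V_0)$ comes from $H_{2d+2-2m}(V_0)$. The lowest weight part of the latter group is the image of $\bigoplus H^{2m-2}(V_i)$. By the strictness of morphisms of mixed Hodge structures, the class of $(\tilde z|_{V_i})_i$ lies in the image of the algebraic map
\[\alpha:\bigoplus H^{2m-2}(V_i)\to\bigoplus H^{2m}(V_i)\]
given by push-forward to $\sV$ followed by restriction. Since $\sM_\homo(\C)$ is semi-simple, there is an algebraic $\alpha'$ with $\alpha\alpha'\alpha=\alpha$. So this class is the image of an algebraic class. Subtracting the corresponding vertical cycle from $\tilde z$ gives the required extension.
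\end{proof}

\subsection{Finite fields}
Over a finite field we have no positivity at our disposal, and we use Frobenius instead. For a polynomial $P=\prod(1-\alpha_\nu T)$, write $P^{(m)}=\prod(1-\alpha_\nu^mT)$. We need the following theorem of Deligne (\cite[4.5.1]{weil2}, see also \cite{KM}).

\begin{thm}[Deligne]\label{tgcd}
Let $X$ be smooth, projective and geometrically connected of dimension $d\ge2$ over $\F_q$. Let $(Y_\lambda)$ be a sufficiently general Lefschetz pencil of hypersurface sections of degree $\ge2$, defined over $\F_q$. Suppose that $P^{(m)}$ divides $\det(1-TF_{q^m}\mid H^{d-1}(Y_\lambda))$ for every $m\ge 1$ and every $\lambda\in\P^1(\F_{q^m})$ with $Y_\lambda$ smooth. Then $P$ divides $\det(1-TF_q\mid H^{d-1}(X))$.
\end{thm}

Such pencils exist after a finite extension of $\F_q$.

\begin{thm}\label{tfin}
Suppose that $k=\bar\F_p$ and that \HR\ holds. Then $B(X)$ holds for the special fibre $X$ of every smooth projective $R$-scheme. In particular, if \HR\ holds for $\bar\F_p\langle t\rangle$ or for $\bar\F_p[[t]]$, then $B(X)$ holds for every smooth projective variety over $\bar\F_p$ or over a finite field of characteristic $p$.
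\end{thm}

\begin{proof}
The sign conjecture holds over $k$, so Proposition \ref{pweak} applies. We may assume that $X$ is connected, and we argue by induction on $d=\dim X$. The case $d\le1$ is trivial, so let $d\ge2$.

Let $Y$ be a smooth section and $j\le d-2$. Then $r_j$ is bijective. By induction there is an algebraic isomorphism $\nu:H^{2(d-1)-j}(Y)\to H^j(Y)$, and $r_j\circ\nu\circ{}^tr_j$ is an isomorphism as in \eqref{eqB}. It remains to treat $j=d-1$.

Choose $\F_q$ over which $X$ and a pencil as in Theorem \ref{tgcd} are defined. Over a finite field, idempotents and isomorphisms lift from $\sM_\num$ to $\sM_\homo$. So a numerical motive $N$ has a homological lift $\tilde N$, unique up to isomorphism, and we may put
\[P_N=\det(1-TF\mid H^{d-1}(\tilde N)).\]
This polynomial is multiplicative in $N$, and extension of the base field to $\F_{q^m}$ replaces it by $P_N^{(m)}$. Consider in $\sM_\num(\F_q)$ the motives
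\[M=h^{d-1}(X),\qquad M'=h^{d+1}(X)\otimes\bL^{-1}\simeq M^\vee\otimes\bL^{d-1}.\]
Enlarging $q$, we may assume that $\End(M\oplus M')$ does not grow under finite extensions. Write
\[M=M_0\oplus A,\qquad M'=M_0\oplus A',\]
where $A$ and $A'$ have no simple summand in common. This remains true over every $\F_{q^m}$.

Let $\lambda\in\P^1(\F_{q^m})$ with $Y_\lambda$ smooth. By Proposition \ref{pweak}, the morphism $i^*:h^{d-1}(X)\to h^{d-1}(Y_\lambda)$ has a left inverse over $k$. Averaging its Galois conjugates gives one over $\F_{q^m}$. So $M$ is a summand of $h^{d-1}(Y_\lambda)$ over $\F_{q^m}$. Since
\[h^{d-1}(Y_\lambda)\simeq h^{d-1}(Y_\lambda)^\vee\otimes\bL^{d-1},\]
so is $M'$. A simple object occurs in $M\oplus A'$ as often as it does in $M$ or in $M'$, whichever is more. Hence $M\oplus A'$ is a summand of $h^{d-1}(Y_\lambda)$, and $(P_MP_{A'})^{(m)}$ divides $\det(1-TF_{q^m}\mid H^{d-1}(Y_\lambda))$.

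By Theorem \ref{tgcd}, $P_MP_{A'}$ divides $P_M$, so $P_{A'}=1$. The cohomology of the lift of $A'$ is concentrated in degree $d-1$; hence $A'=0$. Since $\deg P_M=\deg P_{M'}$, we get $A=0$ in the same way. Thus $M'\simeq M$. Lifting this isomorphism to $\sM_\homo$, we get an algebraic isomorphism $H^{d+1}(X)\to H^{d-1}(X)$.

For the last statement, take $\sX=X\times_kR$.
\end{proof}

\section{The conjecture of Lefschetz type over any field}

\begin{prop}\label{plift}
Let $R$ be any discrete valuation ring, and $\sX$ a smooth projective $R$-scheme with special fibre $X$. Suppose that $B(X)$ holds, and that numerically trivial cycles on $\sX_K\times\sX_K$ specialise to numerically trivial cycles on $X\times X$. Then $B(\sX_K)$ holds.
\end{prop}

\begin{proof}
We may assume that $\sX$ has pure relative dimension $d$. Let $j<d$ and $n=d-j$. A relatively ample class gives a morphism
\[L^n:h(\sX_K)\to h(\sX_K)\otimes\bL^{-n}.\]
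Since $\sM_\num(K)$ is semi-simple, there is a correspondence $\nu$ in the opposite direction such that $L^n-L^n\nu L^n$ is numerically trivial.

Specialisation is compatible with the composition of correspondences and with the isomorphism $H^*(\sX_K)\simeq H^*(X)$. If $\nu_0$ is the specialisation of $\nu$, then $L^n-L^n\nu_0L^n$ is numerically trivial by hypothesis. By $B(X)$, the K\"unneth projector $\pi^j$ is algebraic, and so is the inverse $\theta:H^{2d-j}(X)\to H^j(X)$ of $L^n$. The correspondence
\[f=\pi^j\,\theta\,(L^n-L^n\nu_0L^n)\,\pi^j\]
is numerically trivial. It acts as $1-\nu_0L^n$ on $H^j(X)$ and as $0$ in the other degrees. By the trace formula, all its powers have trace $0$ on $H^j(X)$, so it is nilpotent. Hence $\nu_0L^n$ is invertible on $H^j(X)$. Therefore $\nu$ induces an isomorphism $H^{2d-j}(\sX_K)\to H^j(\sX_K)$, and \eqref{eqB} holds.
\end{proof}

The specialisation hypothesis is a case of \NR. Indeed, a smooth projective $R$-scheme is semi-stable, and vertical cycles restrict to zero on its special fibre. So every extension of a class restricts there to the specialisation of that class.

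\begin{thm}\label{tmain}
a) If \NR\ holds for $R=\bar\F_p[[t]]$, then $B(X)$ holds for every smooth projective variety $X$ over every field of characteristic $p$.\\
b) If \NR\ holds for $R=W(\bar\F_p)$ for infinitely many primes $p$, then all the standard conjectures hold over every field of characteristic $0$, and the Hodge conjecture holds for all complex abelian varieties.
\end{thm}

\begin{proof}
Let $X$ be smooth and projective over a field $F$, and let $A_0$ be $\F_p$ in case a) and $\Z$ in case b). Then $X$ descends to a smooth projective scheme $\sX_A$ over a finitely generated $A_0$-subalgebra $A\subset F$. After inverting an element, we may assume that $A$ is \'etale over a polynomial ring $A_0[x_1,\dots,x_n]$.

Choose a homomorphism $A\to\bar\F_p$. In case b), this is possible for all but finitely many $p$, and we take $p\ne\ell$ for which \NR\ holds. Since $R$ is complete, we can lift the images of the $x_i$ to elements of $R$ which are algebraically independent over $A_0$. By Hensel's lemma we get a homomorphism $A\to R$. It is injective, because $A$ is a domain algebraic over $A_0[x_1,\dots,x_n]$.

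Let $\sX=\sX_A\times_AR$. By Theorem \ref{tfin}, $B$ holds for its special fibre. By Proposition \ref{plift}, it holds for $\sX_K$. Both $\sX_K$ and $X$ are obtained from the generic fibre of $\sX_A$ by extension of the base field. Conjecture $B$ is insensitive to such extensions, as one sees by specialising cycles and averaging over Galois conjugates. So $B(X)$ holds.

In characteristic $0$, $B$ implies the other standard conjectures \cite{kleiman2}. It also implies that motivated cycles are algebraic, and Hodge classes on abelian varieties are motivated by Andr\'e's theorem \cite[Th. 0.6.2]{andre}.
\end{proof}

Let $\sV\to S$ be a projective morphism of smooth varieties over a perfect field. The conjecture of \cite{refined}, written $CH^i(X)^{(0)}=CH^i_\num(X)$ there, predicts the following: a numerically trivial class on the generic fibre has an extension to $\sV$ which is orthogonal to all cycles on the fibres over the points of codimension $1$ of $S$.

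\begin{cor}\label{ckahn}
If this conjecture holds over $\bar\F_p$, then $B(X)$ holds for every smooth projective variety $X$ over every field of characteristic $p$.
\end{cor}

\begin{proof}
A semi-stable scheme over $\bar\F_p\langle t\rangle$, with a cycle on its generic fibre, descends to a smooth curve. So \NR\ holds for this ring, and $B$ holds over $\bar\F_p$ by Theorem \ref{tfin}.

In general we may assume that $X$ is the generic fibre of a smooth projective morphism $\sX\to S$, with $S$ smooth and connected over $\bar\F_p$. We argue by induction on $\dim S$. Let $\eta\in S$ be a point of codimension $1$. By induction, $B(\sX_\eta)$ holds. By the conjecture for $\sX\times_S\sX$, Proposition \ref{plift} applies to $\sO_{S,\eta}$, and gives $B(X)$.
\end{proof}

\begin{rk}
The standard conjectures of Lefschetz and Hodge type together imply \HR\ for complete $R$ \cite[Th. 1.6.4]{zhang}. They also imply that homological and numerical equivalence agree, hence \NR. So, granting the conjecture of Hodge type in positive characteristic, the conjecture of Lefschetz type over all fields is equivalent to \NR\ for all complete $R$. We do not know whether, in characteristic $p$, the conjecture of Lefschetz type alone implies \HR.
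\end{rk}

\begin{rk}
The proof of Theorem \ref{tcover} applies \HR\ to a single cycle: the projector of $\Lambda^nT$ or $S^nT$ on $W^{2n}$, where $n=\dim H^d(T)+1$. Over $\bar\F_p$, a counterexample to $B$ would thus produce a homologically trivial cycle of this explicit form which is not extendable.
\end{rk}

\end{document}
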